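\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Inelasticity of soliton collisions for energy-critical NLS in dimension six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study collisions of ground state solitons for the focusing energy-critical NLS on $\R^6$. Given any number of solitons with distinct velocities, we construct a solution that converges to their sum as $t\to+\infty$. We then prove that the collision is inelastic when the solitons move in a common subspace of dimension at most four, which covers every configuration of two or three solitons: if the solution is global and bounded, it contains a nonzero free wave as $t\to-\infty$. No condition is imposed on the scales, the phases or the size of the velocities. The radiation is produced by the scattering of the tail of one soliton by another. It is detected by a sharp decay estimate for solutions that do not radiate.
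\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the focusing energy-critical Schr\"odinger equation
\begin{equation}\label{nls}
(i\partial_t+\Delta)u=-F(u),\qquad F(u)=|u|^{\frac4{d-2}}u,\qquad (t,x)\in I\times\R^d .
\end{equation}
Its $H^1$ solutions conserve the mass $M(u)=\int|u|^2$ and the energy
\[
E(u)=\frac12\int|\nabla u|^2-\frac{d-2}{2d}\int|u|^{\frac{2d}{d-2}} .
\]
The equation is invariant under translations, phase rotations, Galilean boosts and the scaling that preserves $E$. The ground state \cite{Au,Ta}
\[
W(x)=\Big(1+\frac{|x|^2}{d(d-2)}\Big)^{-\frac{d-2}2}
\]
is a stationary solution. It governs the dynamics at low energy.

\begin{theorem}[Dynamics up to the threshold]\label{known}
Let $d\ge3$ and $\|\nabla u_0\|_{L^2}<\|\nabla W\|_{L^2}$. If $E(u_0)<E(W)$, the solution with data $u_0$ is global and scatters. If $E(u_0)=E(W)$, it either scatters in both directions or is, up to symmetries, a particular solution $W^-$ that converges to $W$ in one direction and scatters in the other.
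\end{theorem}

\emph{Remark.} The first statement is due to Kenig and Merle \cite{KM} for radial data and $3\le d\le5$. General data were treated in \cite{KV} ($d\ge5$), \cite{Do} ($d=4$) and the recent preprints \cite{SZ2,CH} ($d=3$). The second statement was proved for radial data in \cite{DM,LZ}. Su and Zhao \cite{SZ} removed the symmetry for $d\ge5$; see \cite{MMMZ} for $d=4$ and \cite{ChW} for $d=3$.\vspace{2mm}

\emph{Remark.} We refer to \cite{MMYZZ} for $\|\nabla u_0\|_{L^2}>\|\nabla W\|_{L^2}$, to \cite{NR} for radial solutions with energy slightly above $E(W)$, and to \cite{Je,JLX} for radial solutions made of two concentric bubbles.\vspace{2mm}

When $d\ge5$ the ground state has finite mass, so it can be boosted within the energy space. This gives the \emph{solitons}
\begin{equation}\label{sol}
\cW_j(t,x)=e^{i\Theta_j}\lambda_j^{-\frac{d-2}2}W\Big(\frac{x-2\xi_jt-x_j}{\lambda_j}\Big),\qquad \Theta_j=\xi_j\cdot x-|\xi_j|^2t+\theta_j .
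\end{equation}
At large energy, the soliton resolution conjecture predicts that a bounded global solution splits asymptotically into solitary waves and a free wave. A solution is a \emph{pure multi-soliton} as $t\to\pm\infty$ if it converges in $\dot H^1$ to a finite sum of solitons \eqref{sol}. A collision is \emph{elastic} if this happens at both ends.

Elastic collisions are typical of integrable equations and are not expected otherwise. Showing that radiation must occur is central to the known results on soliton resolution for radial wave equations \cite{JL,DKM}. For moving solitons there are few such results; see \cite{MM11} for gKdV, and \cite{Pe} for the interaction of a large and a small soliton of a one-dimensional NLS. The closest to ours is the work of Martel and Merle \cite{MM16,MM18} on the energy-critical wave equation on $\R^5$. They constructed two-soliton solutions with collinear speeds, and proved that, outside an exceptional set of parameters, these disperse energy in the past. Their proof relies on finite speed of propagation and on channels of energy, neither of which is available for \eqref{nls}.\vspace{2mm}

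We prove a result of this kind for \eqref{nls}. From now on $d=6$, so that
\[
F(u)=|u|u,\qquad W(x)=(1+|x|^2/24)^{-2}.
\]
Fix $N\ge2$ and parameters $(\xi_j,x_j,\lambda_j,\theta_j)_{1\le j\le N}$, with the $\xi_j$ pairwise distinct. Let $\Pi\subset\R^6$ be a linear subspace containing all $\xi_j$ and $x_j$. We call a function \emph{symmetric} if it is invariant under the orthogonal maps that fix $\Pi$ pointwise. Given functions $b_j(t)$, we write $\cW_j^b$ for \eqref{sol} with $x_j$ replaced by $x_j+b_j(t)$.

\begin{theorem}[Existence of multi-solitons]\label{exist}
There are $T_0>0$, a symmetric solution $u\in C([T_0,\infty);H^1)$ of \eqref{nls}, and Lipschitz functions $b_j:[T_0,\infty)\to\Pi$ tending to $0$ at infinity, such that
\begin{equation}\label{rate}
\Big\|u(t)-\sum_j\cW^b_j(t)\Big\|_{H^1}\lesssim t^{-1},\qquad
\Big\|u(t)-\sum_j\cW^b_j(t)\Big\|_{L^3}+\sum_j|b_j'(t)|\lesssim t^{-8/3}.
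\end{equation}
In particular $\|u(t)-\sum_j\cW_j(t)\|_{H^1}\lesssim t^{-1}$.
\end{theorem}

The main result is the following.

\begin{theorem}[Inelasticity]\label{main}
Assume $\dim\Pi\le4$. Let $u$ be any solution with the properties listed in Theorem \ref{exist}. If $u$ extends to all of $\R$ and is bounded in $\dot H^1$, then there is $u_-\in H^1$ with
\[
e^{-it\Delta}u(t)\rightharpoonup u_-\quad\text{as }t\to-\infty,\qquad\text{and}\qquad u_-\ne0 .
\]
\end{theorem}

\begin{corollary}\label{cor}
A solution as in Theorem \ref{exist} with $\dim\Pi\le4$ is not a pure multi-soliton as $t\to-\infty$, for any number of solitons and any parameters. If it is global and bounded in $\dot H^1$, then for any sets $\Omega_t$ of uniformly bounded measure,
\[
\liminf_{t\to-\infty}\int_{\R^6\setminus\Omega_t}|u(t)|^2\,dx\ge\|u_-\|_{L^2}^2>0 .
\]
\end{corollary}

\emph{Remark.} After a boost and a translation we have $\xi_1=x_1=0$, and we can take $\dim\Pi\le2(N-1)$. So the theorem applies to all configurations of two or three solitons, with any impact parameters. It also applies to any number of solitons moving on a line or in a plane.\vspace{2mm}

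\emph{Remark.} Apart from boundedness, nothing is assumed about the past of $u$. The theorem therefore also excludes a past made only of excited states, or of other localized objects that do not radiate.\vspace{2mm}

\emph{Remark.} We do not prove soliton resolution. Nor do we prove that every pure multi-soliton satisfies \eqref{rate}, or treat $d\ne6$. In dimension six $|F(u)|$ is the mass density, and this is used in an essential way in Section 4.\vspace{2mm}

Here is the plan of the proof of Theorem \ref{main}. In the frame of the first soliton, the tails of the others look like plane waves of amplitude $t^{-4}$. We test the solution against a free spherical wave of size one that passes through this soliton during the times $t\sim T$. The scattering of the plane waves contributes a term of exact order $T^{-3}$. To see this we work at high angular momentum, where the first Born approximation dominates, so no information about the continuous spectrum of the linearized operator is needed. On the other hand, if $u_-=0$, we show that the mass at distance $\rho$ from $\Pi$ is $O(\rho^{-2})$ at all times. The same pairing is then $O(T^{-7/2})$, a contradiction.

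The idea that the slowly decaying tails force dispersion comes from \cite{MM18}. The construction follows the backward scheme of \cite{Me,MM06}, with the topological argument of \cite{CMM} and a mixed energy and virial functional in the spirit of \cite{RS}. Section 4 uses the double Duhamel argument of \cite{CKSTT,Tao,KV}, and Section 5 uses Kato's smooth perturbation method \cite{Ka}.\vspace{2mm}

\textbf{Organization of this paper:} Section 2 contains the preliminaries. In Section 3 we construct the multi-solitons. In Section 4 we prove the decay estimate for solutions without radiation. In Section 5 we bound the scattered wave from below. Section 6 proves the main result. Section 7 (Appendix) contains the proofs of Lemma \ref{modul} and Lemma \ref{energy}.

\section{Preliminaries and the linearized operator}
We write $\|\cdot\|_q$ for the norm of $L^q(\R^6)$, and
\[
\langle f,g\rangle=\int f\bar g,\qquad (f,g)=\re\langle f,g\rangle,\qquad \langle x\rangle=(1+|x|^2)^{1/2}.
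\]
Implicit constants may depend on the parameters of the solitons. We use freely the Sobolev and Hardy inequalities $\|f\|_3+\|f/|x-x_0|\|_2\lesssim\|\nabla f\|_2$. The real derivative
\[
F'(z)h=\tfrac32|z|h+\tfrac12|z|^{-1}z^2\bar h
\]
is symmetric and globally Lipschitz in $z$. Hence
\begin{equation}\label{F}
|F(z+h)-F(z)-F'(z)h|\lesssim|h|^2,\qquad |F(z+h)-F(z)-F(h)|\lesssim|z||h| .
\end{equation}

\begin{lemma}[Dispersive and Strichartz estimates, \cite{KT}]\label{stri}
For $2\le q\le\infty$ we have $\|e^{it\Delta}f\|_q\lesssim|t|^{-3+6/q}\|f\|_{q'}$. Let $\cN(I)=L^1_tL^2_x+L^2_tL^{3/2}_x$ on $I\times\R^6$. If $(i\partial_t+\Delta)v=g$ on $I\ni t_0$, then
\[
\|v\|_{L^\infty_tL^2_x}+\|v\|_{L^2_tL^3_x}\lesssim\|v(t_0)\|_2+\|g\|_{\cN(I)} .
\]
\end{lemma}

\begin{lemma}[Local theory, \cite{CW,Caz,KVn}]\label{lwp}
For $u_0\in H^1$ there is a unique maximal solution of \eqref{nls} that is continuous in $H^1$ and locally in time in $L^4_{t,x}$. It depends continuously on $u_0$, and $H^2$ regularity persists. If $0\in I$, $\|u_0\|_{H^1}\le A$ and $\|e^{it\Delta}u_0\|_{L^4(I\times\R^6)}\le\eta_0(A)$, the solution exists on $I$, and the Strichartz norms of $u$ and $\nabla u$ on $I$ are at most $C(A)$.
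\end{lemma}

\begin{lemma}[Radiation]\label{rad}
If $u$ is a global $H^1$ solution, then $e^{-it\Delta}u(t)$ has weak limits $u_\pm$ in $L^2$ as $t\to\pm\infty$. If $u$ is a pure multi-soliton as $t\to\pm\infty$, then $u_\pm=0$.
\end{lemma}

\emph{Proof:} Let $\varphi(t)=e^{it\Delta}\varphi_0$ with $\hat\varphi_0\in C_c^\infty(\R^6\setminus\{0\})$. Then
\begin{equation}\label{pair}
\frac d{dt}\langle u,\varphi\rangle=i\langle F(u),\varphi\rangle .
\end{equation}
The right side is $O(|t|^{-3})$, because $\|F(u)\|_1=M(u)$. This proves the first claim. The second follows from the dispersive estimate, since $W\in L^q$ for $q>3/2$. \qed\vspace{2mm}

For $h=h_1+ih_2$ put
\[
\cL h=-\Delta h-F'(W)h=L_+h_1+iL_-h_2,\qquad L_+=-\Delta-2W,\quad L_-=-\Delta-W,
\]
and $\cQ(h)=(\cL h,h)$. Let $\Lambda=2+x\cdot\nabla$. The following facts are known; see \cite{Rey,DM,LZ}. The form $\cQ$ on $\dot H^1$ has Morse index one, $L_-\ge0$, and the kernel of $\cL$ is
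\[
\mathcal Z=\operatorname{span}_\R\{iW,\ \Lambda W,\ \partial_1W,\dots,\partial_6W\}.
\]
There are $e_0>0$ and nonzero real radial Schwartz functions $\cY_1,\cY_2$ with
\[
L_+\cY_1=-e_0\cY_2,\qquad L_-\cY_2=e_0\cY_1 .
\]

\begin{lemma}[Coercivity]\label{coer}
There are $c_0,C>0$ such that $\cQ(h)\ge c_0\|\nabla h^\perp\|_2^2-C(h,\cY_2)^2$ for all $h\in\dot H^1$, where $h^\perp$ is the $\dot H^1$-projection of $h$ onto $\mathcal Z^\perp$.
\end{lemma}

\emph{Proof:} We have $\cQ(\cY_1)=-(L_-\cY_2,\cY_2)<0$. The $\cQ$-orthogonal complement of $\cY_1$ is $\{(h,\cY_2)=0\}$. On this space, therefore, $\cQ$ is nonnegative and vanishes only on $\mathcal Z$. Since $\cQ$ is a compact perturbation of $\|\nabla h\|_2^2$, it controls $\|\nabla h^\perp\|_2^2$ there. A general $h$ is reduced to this case by subtracting a multiple of $\cY_1$. \qed\vspace{2mm}

Finally we record the equation for the error. Let $X_j=x-2\xi_jt$ and $w_j=\langle X_j\rangle^{-4}$. For bounded $b_j(t)$, set
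\[
\cT_jh=e^{i\Theta_j}\lambda_j^{-2}h\Big(\frac{X_j-x_j-b_j}{\lambda_j}\Big),\qquad \Xi_j=\lambda_j^{-1}\cT_j(b_j'\cdot\nabla W).
\]
Then $\cW_j^b=\cT_jW$ and $(i\partial_t+\Delta)\cW_j^b=-F(\cW_j^b)-i\Xi_j$. With $\cW=\sum_j\cW^b_j$ and $\eps=u-\cW$, we get
\begin{equation}\label{eqeps}
(i\partial_t+\Delta)\eps=-G,\qquad G=F(\cW+\eps)-F(\cW)+S-i\sum_j\Xi_j,
\end{equation}
where $S=F(\cW)-\sum_jF(\cW_j^b)$. For large $t$,
\begin{equation}\label{S}
|S|+|\nabla S|\lesssim\sum_{j\ne k}w_jw_k\lesssim t^{-4}\sum_jw_j,\qquad |\Xi_j|\lesssim|b_j'|\langle X_j\rangle^{-5}.
\end{equation}

\section{Construction of multi-solitons}
In this section we prove Theorem \ref{exist}. The main step is an estimate that is uniform in the final time.

\begin{proposition}\label{unif}
There is $T_0$ such that for every $T>T_0$ there are a symmetric solution on $[T_0,T]$ and $C^1$ functions $b_j:[T_0,T]\to\Pi$, with $b_j(T)=0$, for which \eqref{rate} holds with constants independent of $T$.
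\end{proposition}

Throughout, $T_0$ is large, and $o(1)$ refers to $t\to\infty$, uniformly in $T$.

\subsection{Decomposition}
Put $[h]_j=(\cT_j^{-1}\eps,h)$. Fix a real radial $Z\in C_c^\infty$ with $(Z,\cY_2)\neq0$ and $(\nabla Z,\nabla W)\ne0$. While $u(t)$ is close to $\sum\cW_j(t)$ in $H^1$, the implicit function theorem gives unique small $C^1$ functions $b_j(t)$ such that
\begin{equation}\label{orth}
[\partial_aZ]_j=0,\qquad 1\le a\le6,\quad 1\le j\le N .
\end{equation}
If $u$ is symmetric, then $b_j\in\Pi$ by uniqueness. We set $\alpha_j^\pm=[\cY_2\pm i\cY_1]_j$ and $e_j=e_0\lambda_j^{-2}$.

We remove from $\eps$ a phase that agrees with that of the $j$-th soliton near its center, and with the pseudo-conformal phase far from all centers. Let $\vartheta:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,\frac13]$ and to $0$ on $[\frac25,\infty)$. Define
\begin{equation}\label{phi}
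\phi=\frac{|x|^2}{4t}-\sum_j\frac{|X_j|^2}{4t}\,\vartheta\Big(\frac{\log|X_j|}{\log t}\Big),\qquad v=e^{-i\phi}\eps,\qquad \cU=e^{-i\phi}\cW .
\end{equation}
Thus $\phi=\Theta_j-\theta_j$ where $|X_j|\le t^{1/3}$. Our functional is
\[
\cH=\frac12\|\nabla v\|_2^2-\int\mathfrak n\,dx,\qquad \mathfrak n=\tfrac13|\cU+v|^3-\tfrac13|\cU|^3-\re\big(F(\cU)\bar v\big).
\]
We also fix smooth functions $\chi_0,\dots,\chi_N\ge0$ with $\sum_{j=0}^N\chi_j^2=1$. For $j\ge1$ we require $\chi_j=1$ where $|X_j|\le t^{1/6}$ and $\chi_j=0$ where $|X_j|\ge t^{1/3}$. We choose them so that $\sum_{j\ge0}|\nabla\chi_j|\lesssim(\log t)^{-1}\sum_{j\ge1}|X_j|^{-1}$.

For $\beta\in\R^N$ we solve \eqref{nls} backward from the symmetric data
\begin{equation}\label{data}
u(T)=\sum_j\cT_j(W+\beta_jZ),\qquad b(T)=0 ,
\end{equation}
which satisfy \eqref{orth}. The bootstrap assumptions are
\begin{equation}\label{boot}
\begin{gathered}
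\|\nabla(\chi_0v)\|_2\le t^{-11/4},\qquad \|\nabla v\|_2\le t^{-11/4}(\log t)^{3/4},\\
\|\eps\|_{H^1}+|b|\le t^{-1/2},\qquad |\alpha^-|\le t^{-3}.
\end{gathered}
\end{equation}
They imply $\|\eps\|_3\lesssim\|\nabla v\|_2\lesssim t^{-8/3}$. The next two lemmas are proved in the Appendix.

\begin{lemma}[Modulation equations]\label{modul}
Under \eqref{boot} we have $|b'|\lesssim\|\eps\|_3+t^{-4}$ and
\[
\Big|\frac d{dt}[W]_j\Big|+\Big|\frac d{dt}[i\Lambda W]_j\Big|+\Big|\frac d{dt}\alpha_j^\pm\mp e_j\alpha_j^\pm\Big|\lesssim t^{-4}.
\]
\end{lemma}

\begin{lemma}[Energy estimate]\label{energy}
Under \eqref{boot} the following hold.

(a) $-\cH'(t)\le(1+o(1))\,t^{-13/2}$.

(b) If $|\alpha^+_j|+|[W]_j|+|[i\Lambda W]_j|\lesssim t^{-3}$ for all $j$, there is $\cK(t)\ge\|\nabla(\chi_0v)\|_2$ with
\[
\cK^2\le2\cH+o(t^{-11/2}),\qquad \|\nabla v\|_2\lesssim(\log t)^{1/2}\,\cK+t^{-3}.
\]
\end{lemma}

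\subsection{Uniform estimates and passage to the limit}
\emph{Proof of Proposition \ref{unif}:} The map $\beta\mapsto\alpha^-(T)$ is linear and equals $(Z,\cY_2)\mathrm{Id}+o(1)$. So we may parametrize the data by $a=\alpha^-(T)$, and we take $|a|\le T^{-3}$. Then $|\beta|\lesssim T^{-3}$. Let $t^*(a)\ge T_0$ be the infimum of the times $t\ge T_0$ such that the solution exists and \eqref{boot} holds on $[t,T]$. By Lemma \ref{lwp}, a solution close to $\sum\cW_j(t)$ in $H^1$ extends for a fixed time. So the solution exists slightly beyond $t^*$.\vspace{2mm}

\emph{Step 1: improvement of all the bounds except that on $\alpha^-$.} Integrating Lemma \ref{modul} backward from $T$ gives
\[
|b|\lesssim t^{-5/3},\qquad |\alpha_j^+|+|[W]_j|+|[i\Lambda W]_j|\lesssim t^{-3}.
\]
Since $|\cH(T)|\lesssim T^{-6}$, Lemma \ref{energy}(a) gives $\cH\le(\frac2{11}+o(1))t^{-11/2}$. Hence $\cK^2\le(\frac4{11}+o(1))t^{-11/2}$ by part (b). This strictly improves the first line of \eqref{boot}.

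By \eqref{eqeps} and \eqref{S},
\[
\Big|\frac d{dt}\|\eps\|_2^2\Big|\lesssim\|\eps\|_3^2+(\|S\|_{3/2}+|b'|)\|\eps\|_3\lesssim t^{-16/3},
\]
so $\|\eps\|_2\lesssim t^{-2}$. The energies $E(\cW_j^b)$ are constant, and $E(\cW)=\sum E(\cW_j^b)+O(t^{-2})$. Also
\[
E(u)=E(\cW)+\tfrac12\|\nabla\eps\|_2^2+O(\|\eps\|_2+\|\eps\|_3).
\]
Conservation of energy between $t$ and $T$ now gives $\|\nabla\eps\|_2\lesssim t^{-1}$. This improves the bound on $\|\eps\|_{H^1}+|b|$, and shows that \eqref{rate} holds on $[t^*,T]$.\vspace{2mm}

\emph{Step 2: choice of $a$.} Suppose that $t^*(a)>T_0$ for every $a$. By Step 1, $|\alpha^-|=t^{-3}$ at $t=t^*$. At any time where \eqref{boot} holds with this equality, Lemma \ref{modul} gives
\[
\frac d{dt}\big(t^6|\alpha^-|^2\big)\le-2\min_je_j+Ct^{-1}<0 .
\]
Hence $t^*$ is continuous in $a$, and $t^*=T$ when $|a|=T^{-3}$. Then $a\mapsto(t^*/T)^3\alpha^-(t^*)$ is a retraction of a closed ball onto its boundary, which is impossible. So $t^*(a)=T_0$ for some $a$. \qed\vspace{2mm}

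\emph{Proof of Theorem \ref{exist}:} Let $u_n$ and $b^n$ be given by Proposition \ref{unif} with $T=n$. On compact time intervals, $u_n$ is bounded in $L^\infty H^1$ and $\partial_tu_n$ is bounded in $L^\infty H^{-1}$. By Lemma \ref{lwp}, the Strichartz norms of $u_n$ and $\nabla u_n$ are also bounded. Along a subsequence, $b^n\to b$ locally uniformly, $u_n\to u$ in $C_tL^2_{\rm loc}$, and $u_n(t)\rightharpoonup u(t)$ in $H^1$ for each $t$. The limit is a symmetric solution with locally finite Strichartz norms, so it is continuous in $H^1$. The bounds \eqref{rate} and $|b|\lesssim t^{-5/3}$ pass to the limit. \qed

\section{Decay of solutions without radiation}
Let $y$ denote the orthogonal projection of $x$ onto $\Pi^\perp$. The result of this section does not involve solitons.

\begin{proposition}\label{decay}
Assume $\dim\Pi\le4$. Let $u$ be a symmetric global solution, bounded in $H^1$, with $u_+=u_-=0$. Then
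\begin{equation}\label{m}
m(\rho):=\sup_{t\in\R}\int_{|y|\ge\rho}|u(t,x)|^2\,dx\lesssim_u\rho^{-2}\qquad\text{for all }\rho>0 .
\end{equation}
\end{proposition}

\emph{Remark.} The exponent is sharp, as $u=W$ shows.\vspace{2mm}

\emph{Proof:} Constants may depend on $\sup_t\|u(t)\|_{H^1}$. Let $\rho$ be large and $L\ge1$. Let $\chi=\chi^*(y/\rho)$, where $\chi^*$ is smooth, $0\le\chi^*\le1$, $\chi^*=0$ for $|y|\le\frac12$ and $\chi^*=1$ for $|y|\ge1$. Fix $t$ and put $p_\pm=e^{\mp iL\Delta}u(t\pm L)$.\vspace{2mm}

\emph{Step 1: the potential is small away from $\Pi$.} Since $\dim\Pi^\perp\ge2$, a unit ball $B$ meeting $\{|y|\ge\rho/2\}$ has at least $c\rho$ disjoint images under rotations fixing $\Pi$. So $\|u\|_{H^1(B)}\lesssim\rho^{-1/2}$. Covering by such balls with bounded overlap and using the Sobolev inequality on each, we get
\[
\int_{|y|\ge\rho/2}|u|^3\lesssim\sum_B\|u\|_{H^1(B)}^3\lesssim\rho^{-1/2}
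\]
at all times.\vspace{2mm}

\emph{Step 2: short times.} We have
\[
(i\partial_t+\Delta)(\chi u)=-|u|\,\chi u+[\Delta,\chi]u,\qquad \|[\Delta,\chi]u\|_2\lesssim\rho^{-1}.
\]
By Step 1, $\||u|\chi u\|_{3/2}\lesssim\rho^{-1/6}\|\chi u\|_3$. For $\rho\ge\rho_0$, with $\rho_0$ independent of $L$, Lemma \ref{stri} on $[t-L,t+L]$ therefore gives $\|\chi u\|_{L^2L^3}\lesssim\|\chi u(t)\|_2+L/\rho$. The bound on $[\Delta,\chi]$ also gives $\|[\chi,e^{\mp iL\Delta}]f\|_2\lesssim L\rho^{-1}\|f\|_{H^1}$. By the Duhamel formula for $\chi u$,
\[
\|\chi(u(t)-p_\pm)\|_2\lesssim\rho^{-1/6}\|\chi u(t)\|_2+L/\rho .
\]
After increasing $\rho_0$, this implies
\begin{equation}\label{short}
\|\chi u(t)\|_2^2\lesssim|\langle\chi^2p_+,p_-\rangle|+L^2\rho^{-2}.
\end{equation}

\emph{Step 3: long times.} Since $u_\pm=0$,
\[
p_\pm=\mp i\int_L^\infty e^{\mp ia\Delta}F(u(t\pm a))\,da .
\]
These integrals converge absolutely in $L^\infty$. Let $\Psi=\chi^2\zeta(x/R)$, where $\zeta\in C_c^\infty$, $\zeta(0)=1$ and $R\ge\rho$. For $a,a'>0$ and $x,x'\in\R^6$, put
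\[
s=\frac{aa'}{a+a'},\qquad x_*=\frac{a'x+ax'}{a+a'} .
\]
For every $z\in\R^6$,
\[
\frac{|z-x|^2}{a}+\frac{|z-x'|^2}{a'}=\frac{|z-x_*|^2}{s}+\frac{|x-x'|^2}{a+a'} .
\]
We insert the explicit kernel of $e^{it\Delta}$, integrate first in $z$, and use $|F(u)|=|u|^2$. This yields
\begin{equation}\label{dd}
|\langle\Psi p_+,p_-\rangle|\le\int_L^\infty\!\!\int_L^\infty\!\!\iint\frac{|(e^{-is\Delta}\Psi)(x_*)|}{(4\pi(a+a'))^{3}}\,|u(t+a,x)|^2|u(t-a',x')|^2\,dx\,dx'\,da\,da' .
\end{equation}

The function $\chi^2$ is a constant minus a test function of $y$. Hence $\||\xi|^k\hat\Psi\|_1\lesssim\rho^{-k}$ for $k=0,4$, uniformly in $R$. In particular $|e^{-is\Delta}\Psi|\lesssim1$. So the part of \eqref{dd} where $|y|\ge\rho/4$ or $|y'|\ge\rho/4$ is $O(L^{-1}m(\rho/4))$.

In the remaining part, $x_*$ is within $\rho/4$ of $\Pi$ by convexity, so $\Psi(x_*)=\Delta\Psi(x_*)=0$. Taylor's formula in $s$ gives $|(e^{-is\Delta}\Psi)(x_*)|\lesssim s^2\rho^{-4}$. Since $s\le\min(a,a')$, this part is at most a constant times
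\[
\int_0^\infty\!\!\int_a^\infty\frac{\min(1,a^2\rho^{-4})}{(a')^3}\,da'\,da\lesssim\rho^{-2}.
\]

\emph{Step 4: iteration.} Let $R\to\infty$ and use \eqref{short}. We obtain
\[
m(\rho)\le CL^2\rho^{-2}+CL^{-1}m(\rho/4)\qquad(\rho\ge\rho_0),
\]
with $C$ independent of $L$. Take $L\ge32C$. Then $\rho^2m(\rho)\le CL^2+\frac12(\rho/4)^2m(\rho/4)$. Since $m\le M(u)$, \eqref{m} follows by iteration. \qed

\section{Scattering of the tails by a soliton}
In this section $u$ is any solution satisfying \eqref{rate} with $b_j\to0$, so that $|b|\lesssim t^{-5/3}$. Relabel the solitons so that $\xi_1$ is an extreme point of the convex hull of the $\xi_j$. After a boost and a translation along $\Pi$, a scaling and a phase rotation, we may assume that
\begin{equation}\label{norm}
\cW_1=W,\qquad 0\notin\operatorname{conv}\{\xi_2,\dots,\xi_N\}.
\end{equation}
Put $\kappa=|\xi_2|$, and fix a unit vector $\nu$.

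\subsection{Test waves}
Let $\cS_\ell$ be the space of spherical harmonics of degree $\ell$ on $S^5$. Let $P_\ell$ be the corresponding projection in the angular variable. It commutes with $e^{it\Delta}$, with multiplication by $W$ and with complex conjugation. A \emph{polynomial} is a finite sum of spherical harmonics. For a polynomial $Y$ put
\[
H_Y(x)=\int_{S^5}e^{ix\cdot\omega}Y(\omega)\,d\omega .
\]
If $Y\in\cS_\ell$, then by \cite[Chapter IV]{SW},
\begin{equation}\label{herg}
H_Y(r\omega)=(2\pi)^3i^\ell r^{-2}J_{\ell+2}(r)Y(\omega).
\end{equation}

Fix a nonzero $\eta\in C_c^\infty((1,2))$ with $\eta\ge0$, and write $\tilde\eta(\sigma)=\int e^{i\sigma s}\eta(s)\,ds$. Fix also $\zeta\in C_c^\infty((\kappa^2/2,2\kappa^2))$ with $\zeta(\kappa^2)=1$. We define the free wave
\begin{equation}\label{test}
\varphi_{T,Y}(t,x)=\frac1{2\pi}\int T\tilde\eta\big(T(\tau-\kappa^2)\big)\,\zeta(\tau)\,e^{-i\tau t}H_Y(\sqrt\tau x)\,d\tau .
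\end{equation}
Its spatial Fourier transform belongs to $C_c^\infty(\R^6\setminus\{0\})$. The goal of this section is the following lower bound.

\begin{proposition}\label{signal}
There is a polynomial $q$ such that, for $Y=(\nu\cdot\omega)^4q(\omega)$,
\[
\limsup_{T\to\infty}\,T^3\,\big|\langle\eps(T/2),\varphi_{T,Y}(T/2)\rangle\big|>0 .
\]
\end{proposition}

\begin{lemma}\label{tests}
Let $Y$ be a fixed polynomial, $\varphi=\varphi_{T,Y}$, and $T\to\infty$.

(a) $\|\varphi\|_{L^\infty L^2}+\|\varphi\|_{L^2L^3}\lesssim T^{1/2}$.

(b) With $\varphi^0=\eta(t/T)e^{-i\kappa^2t}H_Y(\kappa x)$, we have $\|W^{1/2}(\varphi-\varphi^0)\|_{L^2(\R\times\R^6)}=o(T^{1/2})$.

(c) If $Y=(\nu\cdot\omega)^4q$ with $q$ a polynomial, $t\le T/2$ and $\rho=T+|t|$, then
\[
|\varphi(t,x)|\lesssim\rho^{-5/2}\big(\min(1,|\nu\cdot x|^4\rho^{-4})+\rho^{-2}\big).
\]
\end{lemma}

\emph{Proof:} (a) The Fourier transform of $\varphi(0)$ is a constant times
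\[
|\xi|^{-4}\,T\tilde\eta(T(|\xi|^2-\kappa^2))\,\zeta(|\xi|^2)\,Y(\xi/|\xi|).
\]
Its $L^2$ norm is $O(T^{1/2})$, and Lemma \ref{stri} applies.

(b) By \eqref{herg}, $|H_Y(x)|\lesssim\langle x\rangle^{-5/2}$. So $\tau\mapsto\zeta(\tau)W^{1/2}H_Y(\sqrt\tau\,\cdot)$ is bounded and continuous in $L^2$. The claim follows from Plancherel's theorem in $t$.

(c) We can write $\varphi(t)=\int\eta(s/T)e^{-i\kappa^2s}\psi(t-s)\,ds$, where
\[
\psi(t,x)=\frac1{2\pi}\int\zeta(\tau)e^{-i\tau t}H_Y(\sqrt\tau x)\,d\tau .
\]
The group speeds $2\sqrt\tau$ in $\psi$ exceed $\sqrt2\kappa$. By nonstationary phase, $|\psi(t,x)|\lesssim\langle t\rangle^{-10}$ for $|x|\le\kappa|t|$. On the support of $\eta(s/T)$ we have $s-t\ge\rho/3$. This proves (c) for $|x|\le\kappa\rho/3$.

For the other $x$, we use $|\varphi(t,x)|\lesssim\sup_{\tau\in\operatorname{supp}\zeta}|H_Y(\sqrt\tau x)|$ and $H_Y=\partial_\nu^4H_q$. For $r=|x|\ge1$, \eqref{herg} and the asymptotics of Bessel functions give $H_q=\sum_\pm e^{\pm ir}a_\pm(x)$, with $a_\pm$ symbols of order $-5/2$. Let $\gamma=\partial_\nu r=\nu\cdot x/r$, which is a symbol of order $0$. Then
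\[
|\partial_\nu^4(e^{\pm ir}a_\pm)|=|(\partial_\nu\pm i\gamma)^4a_\pm|\lesssim r^{-5/2}(|\gamma|+r^{-1/2})^4 ,
\]
and (c) follows. \qed

\subsection{The equation at fixed angular momentum}
For $k\ge2$ and $|x|\le ct$, with $c>0$ small, the formula for $W$ gives
\begin{equation}\label{tail}
\cW_k^b=c_kt^{-4}e^{i(\xi_k\cdot x-|\xi_k|^2t)}+O(t^{-5}\langle x\rangle),\qquad c_k=36\lambda_k^2|\xi_k|^{-4}e^{i\theta_k}\neq0 .
\end{equation}
We define the incident field $f$ and the remainder $\cR$ by
\[
f=t^{-4}\sum_{k\ge2}c_ke^{i(\xi_k\cdot x-|\xi_k|^2t)},\qquad G=F'(W)(f+\eps)+\cR .
\]

\begin{lemma}\label{rem}
For each fixed $\ell\ge2$, $\|P_\ell\cR\|_{\cN([T,\infty))}=o(T^{-7/2})$ as $T\to\infty$.
\end{lemma}

\emph{Proof:} Constants may depend on $\ell$. We use the bound $|P_\ell h(r\omega)|\lesssim\|h(r\,\cdot)\|_{L^1(S^5)}$. For $k\ge2$, direct integration on the sphere $|x|=r$ gives
\begin{equation}\label{avg}
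\begin{gathered}
\int_{S^5}\langle X_k\rangle^{-4}\lesssim(t+r)^{-4},\qquad \int_{S^5}\langle X_k\rangle^{-5}\lesssim(t+r)^{-5}\log t,\\
\int_{S^5}\langle X_k\rangle^{-6}\lesssim(t+r)^{-5}\langle r-2|\xi_k|t\rangle^{-1}.
\end{gathered}
\end{equation}
Write $\cR=\cR_1+\cR_2+\cR_3-i\sum_j\Xi_j$, where
\[
\cR_1=F(\cW+\eps)-F(\cW)-F'(\cW)\eps,\quad \cR_2=(F'(\cW)-F'(W))\eps,\quad \cR_3=S-F'(W)f .
\]

By \eqref{F}, $\|\cR_1\|_{3/2}\lesssim t^{-16/3}$.

Next, $|\cR_2|\lesssim(|b|w_1+\sum_{k\ge2}w_k)|\eps|$. The last bound in \eqref{avg} shows that the norm of $w_k$ in $L^3(r^5dr;L^{3/2}(S^5))$ is $O(t^{-5/3})$ for $k\ge2$. By H\"older's inequality, $\|P_\ell\cR_2\|_{3/2}\lesssim t^{-5/3}\|\eps\|_3\lesssim t^{-13/3}$.

For $|x|\le ct$, \eqref{F} and \eqref{tail} give $|\cR_3|\lesssim t^{-5}\langle x\rangle^{-3}+t^{-8}$. For $|x|\ge ct$, \eqref{S} gives $|\cR_3|\lesssim t^{-4}\sum_jw_j$. With \eqref{avg}, we get $\|P_\ell\cR_3\|_2\lesssim t^{-5}\log t$.

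Finally, $P_\ell\nabla W=0$ and $|\Xi_1-b_1'\cdot\nabla W|\lesssim|b||b'|\langle x\rangle^{-6}$, so $\|P_\ell\Xi_1\|_{3/2}\lesssim t^{-13/3}$. For $k\ge2$, \eqref{avg} gives $\|P_\ell\Xi_k\|_2\lesssim t^{-14/3}\log t$.

We measure the $L^{3/2}_x$ bounds in $L^2_t$ and the $L^2_x$ bounds in $L^1_t$. The total is $O(T^{-11/3}\log T)$. \qed\vspace{2mm}

The potential is a small perturbation at high angular momentum.

\begin{lemma}\label{kato}
$\displaystyle\delta_\ell:=\int_0^\infty\|W^{1/2}e^{-it\Delta}W^{1/2}P_\ell\|_{L^2\to L^2}\,dt\to0$ as $\ell\to\infty$.
\end{lemma}

\emph{Proof:} Since $W^{1/2}\in L^4\cap L^\infty$, the operator $W^{1/2}e^{-it\Delta}W^{1/2}$ has norm $O(\langle t\rangle^{-3/2})$. For $t\ne0$ it is compact, because it becomes Hilbert--Schmidt when $W$ is truncated to a ball. The projections $P_\ell$ are self-adjoint and tend to $0$ strongly. So the integrand tends to $0$ for each $t>0$, and dominated convergence applies. \qed

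\subsection{The Born approximation}
For $Y,Y'\in\cS_\ell$ and $k>0$, \eqref{herg} gives
\begin{equation}\label{sigma}
\begin{gathered}
\int W(x)H_{Y'}(kx)\overline{H_Y(kx)}\,dx=\sigma_\ell(k)\langle Y',Y\rangle_{L^2(S^5)},\\
\sigma_\ell(k)=(2\pi)^6k^{-4}\int_0^\infty W(r)J_{\ell+2}(kr)^2\,r\,dr .
\end{gathered}
\end{equation}
We have $W\le576r^{-4}$ everywhere and $W\gtrsim r^{-4}$ for $r\ge1$. By \cite[\S13.41]{Wa},
\[
\int_0^\infty J_\mu(s)^2s^{-3}\,ds=\frac1{4\mu(\mu^2-1)}\qquad(\mu>1).
\]
The bound $|J_\mu(s)|\le(s/2)^\mu/\Gamma(\mu+1)$ shows that a bounded range of $s$ contributes negligibly as $\mu\to\infty$. Hence, for fixed $k$ and large $\ell$,
\begin{equation}\label{sig}
\sigma_\ell(k)\sim\ell^{-3}.
\end{equation}

Let $\Gamma_{\ell,\omega}\in\cS_\ell$ be the zonal harmonic that reproduces the value at $\omega$. Then
\[
\|\Gamma_{\ell,\omega}\|_{L^2(S^5)}\sim\ell^2,\qquad P_\ell e^{ik\omega\cdot x}=H_{\Gamma_{\ell,\omega}}(kx).
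\]
If $\omega'\ne\pm\omega$, then $\Gamma_{\ell,\omega}(\omega')/\Gamma_{\ell,\omega}(\omega)\to0$ as $\ell\to\infty$. Indeed, this ratio is $C_\ell^{(2)}(\omega\cdot\omega')/C_\ell^{(2)}(1)=O(\ell^{-2})$, where $C^{(2)}_\ell$ is the Gegenbauer polynomial. By \eqref{norm}, the directions $\xi_k/\kappa$ with $|\xi_k|=\kappa$ are distinct and no two are antipodal. Their zonal harmonics are therefore asymptotically orthogonal. For large $\ell$,
\begin{equation}\label{Gam}
\Gamma_\ell:=\sum_{|\xi_k|=\kappa}c_k\Gamma_{\ell,\xi_k/\kappa}\qquad\text{satisfies}\qquad\|\Gamma_\ell\|_{L^2(S^5)}\sim\ell^2 .
\end{equation}

Define $A_\ell(T)\in\cS_\ell$ by
\[
\langle A_\ell(T),Y\rangle_{L^2(S^5)}=iT^3\langle\eps(T/2),\varphi_{T,Y}(T/2)\rangle\qquad(Y\in\cS_\ell).
\]

\begin{lemma}\label{born}
There are $\ell_0$ and $C$ such that, for every $\ell\ge\ell_0$,
\[
C^{-1}\ell^{-1}\le\liminf_{T\to\infty}\|A_\ell(T)\|_{L^2(S^5)}\le\limsup_{T\to\infty}\|A_\ell(T)\|_{L^2(S^5)}\le C\ell^{-1}.
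\]
\end{lemma}

\emph{Proof:} Write $\eps_\ell=P_\ell\eps$, $f_\ell=P_\ell f$, and $|||h|||=\|W^{1/2}h\|_{L^2([T/2,\infty)\times\R^6)}$. In this proof the $o(\cdot)$ terms are taken as $T\to\infty$ with $\ell$ fixed. All other constants are independent of $\ell$.\vspace{2mm}

\emph{Step 1: a bound for $\eps_\ell$.} By \eqref{sigma} and \eqref{sig}, $|||f_\ell|||\lesssim\ell^{1/2}T^{-7/2}$. Since $W^{1/2}\in L^6$, we have $|||h|||\lesssim\|h\|_{L^2L^3}$. In particular $|||\eps_\ell|||<\infty$ by \eqref{rate}. Since $\eps(t)\to0$ in $L^2$,
\[
\eps_\ell(t)=-i\int_t^\infty e^{i(t-s)\Delta}\big(F'(W)(f_\ell+\eps_\ell)+P_\ell\cR\big)(s)\,ds .
\]
Recall that $|F'(W)h|\le2W|h|$. Young's inequality in time, together with Lemmas \ref{stri} and \ref{rem}, gives
\[
|||\eps_\ell|||\le2\delta_\ell\big(|||f_\ell|||+|||\eps_\ell|||\big)+o(T^{-7/2}).
\]
By Lemma \ref{kato}, for large $\ell$,
\begin{equation}\label{epsl}
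|||\eps_\ell|||\lesssim\delta_\ell\,\ell^{1/2}T^{-7/2}+o(T^{-7/2}).
\end{equation}

\emph{Step 2: the pairing.} Let $Y\in\cS_\ell$ have norm one, and let $\varphi=\varphi_{T,Y}$. By \eqref{eqeps},
\[
i\langle\eps(T/2),\varphi(T/2)\rangle=\int_{T/2}^\infty\langle P_\ell G,\varphi\rangle\,dt .
\]
The contribution of $P_\ell\cR$ is $o(T^{-3})$ by Lemmas \ref{rem} and \ref{tests}(a). In the other terms, Step 1 and Lemma \ref{tests}(b) allow us to replace $\varphi$ by $\varphi^0$, with an error $o(T^{-3})$. Since $|||\varphi^0|||\lesssim\ell^{-3/2}T^{1/2}$, \eqref{epsl} bounds the contribution of $F'(W)\eps_\ell$ by $C\delta_\ell\ell^{-1}T^{-3}+o(T^{-3})$.

It remains to consider $F'(W)f_\ell=\frac32Wf_\ell+\frac12W\bar f_\ell$. After the integration in $x$, each term is a constant times $\int t^{-4}\eta(t/T)e^{i\Omega t}dt$, with $\Omega=\kappa^2\mp|\xi_k|^2$. This integral is $O(T^{-4})$ unless $\Omega=0$. By \eqref{sigma}, the terms with $\Omega=0$ add up to
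\[
c_\eta T^{-3}\sigma_\ell(\kappa)\langle\Gamma_\ell,Y\rangle_{L^2(S^5)},\qquad c_\eta=\frac32\int s^{-4}\eta(s)\,ds>0 .
\]
Since $\cS_\ell$ is finite dimensional, we conclude that
\[
\limsup_{T\to\infty}\|A_\ell(T)-c_\eta\sigma_\ell(\kappa)\Gamma_\ell\|_{L^2(S^5)}\lesssim\delta_\ell\,\ell^{-1}.
\]
The lemma follows from \eqref{sig}, \eqref{Gam} and Lemma \ref{kato}. \qed\vspace{2mm}

\emph{Proof of Proposition \ref{signal}:} By a diagonal argument there is a sequence $T_n\to\infty$ such that $A_\ell(T_n)$ has a limit $A_\ell$ for every $\ell\ge\ell_0$. By Lemma \ref{born}, $A=\sum_{\ell\ge\ell_0}A_\ell$ is a nonzero element of $L^2(S^5)$. It is orthogonal to $\cS_<=\bigoplus_{\ell<\ell_0}\cS_\ell$.

Let $\mathcal I$ be the space of polynomials of the form $(\nu\cdot\omega)^4q$. It is dense in $L^2(S^5)$, because polynomials are dense and $\nu\cdot\omega\neq0$ almost everywhere. Suppose that the proposition fails. Then $\langle A,Y\rangle=0$ for every $Y\in\mathcal I$ that is orthogonal to $\cS_<$. Since $\cS_<$ is finite dimensional, linear algebra gives $A'\in\cS_<$ with $\langle A,Y\rangle=\langle A',Y\rangle$ for all $Y\in\mathcal I$. By density $A=A'$. Hence $A=0$, a contradiction. \qed

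\section{Proof of main result}
\emph{Proof of Theorem \ref{main}:} The solution is bounded in $H^1$ by conservation of mass. By Lemma \ref{rad}, the weak limit $u_-$ exists, it belongs to $H^1$, and $u_+=0$. Assume that $u_-=0$. The hypotheses and this assumption are preserved by the transformations leading to \eqref{norm}, so we may assume \eqref{norm}. By Proposition \ref{decay}, $u$ satisfies \eqref{m}.

Choose a unit vector $\nu\in\Pi^\perp$, so that $|\nu\cdot x|\le|y|$. Let $Y$ be given by Proposition \ref{signal}, and let $\varphi=\varphi_{T,Y}$. Summing \eqref{m} over dyadic shells gives
\[
\int|u(t)|^2\min(1,|y|^4\rho^{-4})\,dx\lesssim\rho^{-2}.
\]
We integrate \eqref{pair} from $-\infty$, using $u_-=0$ and Lemma \ref{tests}(c):
\begin{equation}\label{past}
|\langle u(T/2),\varphi(T/2)\rangle|\le\int_{-\infty}^{T/2}\!\int|u|^2|\varphi|\,dx\,dt\lesssim\int_{-\infty}^{T/2}(T+|t|)^{-9/2}\,dt\lesssim T^{-7/2}.
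\end{equation}

Next, $\cW_j^b(T/2)$ is the value at time $T/2$ of an exact soliton, with $x_j$ replaced by the constant $x_j+b_j(T/2)\in\Pi$. This soliton has no radiation. Its center stays in $\Pi$, so it satisfies \eqref{m} uniformly in $T$. Thus \eqref{past} holds for each $\cW^b_j$ as well. Subtracting, we get
\[
|\langle\eps(T/2),\varphi(T/2)\rangle|\lesssim T^{-7/2}.
\]
This contradicts Proposition \ref{signal}. Hence $u_-\ne0$. \qed\vspace{2mm}

\emph{Proof of Corollary \ref{cor}:} If $u$ were a pure multi-soliton as $t\to-\infty$, it would be global and bounded in $\dot H^1$, and Lemma \ref{rad} would give $u_-=0$. This contradicts Theorem \ref{main}.

For the second statement, note that $\langle u(t),e^{it\Delta}u_-\rangle\to\|u_-\|_2^2$ as $t\to-\infty$. By the dispersive estimate and density, $\|e^{it\Delta}u_-\|_{L^2(\Omega_t)}\to0$. The claim follows from the Cauchy--Schwarz inequality on $\R^6\setminus\Omega_t$. \qed

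\section{Appendix}
Here we prove the two lemmas stated in Section 3.\vspace{2mm}

\emph{Proof of Lemma \ref{modul}:} By \eqref{eqeps}, the function $\eps_j=\cT_j^{-1}\eps$ satisfies
\[
\partial_t\eps_j=-i\lambda_j^{-2}\cL\eps_j+\lambda_j^{-1}b_j'\cdot\nabla(W+\eps_j)+i\cT_j^{-1}\mathcal E_j,
\]
where $\mathcal E_j=G-F'(\cW_j^b)\eps+i\Xi_j$. By \eqref{F} and \eqref{S},
\[
|\mathcal E_j|\lesssim|S|+|\eps|^2+\sum_{k\ne j}\big(w_k|\eps|+|b'|\langle X_k\rangle^{-5}\big).
\]
Let $h$ be smooth with $|\nabla^nh|\lesssim\langle x\rangle^{-4-n}$ for $n\le2$. Then $\nabla h\in L^{3/2}$. We also have $\int w_j|S|\lesssim t^{-4}$ and, for $k\ne j$,
\[
\|w_jw_k\|_{3/2}+\int w_j\langle X_k\rangle^{-5}\lesssim t^{-3}.
\]
Therefore
\[
\frac d{dt}[h]_j=\lambda_j^{-2}[\cL(ih)]_j+\lambda_j^{-1}(b_j'\cdot\nabla W,h)+O\big(t^{-4}+(\|\eps\|_3+|b'|)(\|\eps\|_3+t^{-3})\big).
\]

Take $h=\partial_aZ$. The left side vanishes by \eqref{orth}, and $(\partial_cW,\partial_aZ)=\frac16\delta_{ac}(\nabla W,\nabla Z)$. This gives $|b'|\lesssim\|\eps\|_3+t^{-4}$, so the error term is $O(t^{-4})$. For radial $h$ we have $(b_j'\cdot\nabla W,h)=0$. The remaining claims follow because $\cL(ih)=0$ for $h=W$ and $h=i\Lambda W$, while $\cL(ih)=\pm e_0h$ for $h=\cY_2\pm i\cY_1$. \qed\vspace{2mm}

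\emph{Proof of Lemma \ref{energy}(a):} The data \eqref{data} are in $H^2$, and $x\eps(T)\in L^2$. Both properties persist, the second because $xS$ and $x\Xi_j$ are in $L^2$ and $|x|^2\cW$ is bounded. So the computation below is justified by truncating the weight $|x|^2$, as for the pseudo-conformal identity \cite{Caz}.\vspace{2mm}

\emph{Step 1: the identity.} Put
\[
\mu=\partial_t\phi+|\nabla\phi|^2,\qquad \mathcal D=2\nabla\phi\cdot\nabla+i\mu,\qquad \Sigma=e^{-i\phi}\Big(iS+\sum_j\Xi_j\Big).
\]
Let $B=F(\cU+v)-F(\cU)$ and $B_1=B-F'(\cU)v$, so that $|B_1|\lesssim|v|^2$. Equation \eqref{eqeps} becomes
\[
\partial_tv=i(\Delta v+B)+\Sigma-(\mathcal D+\Delta\phi)v .
\]
The gradients of $\mathfrak n$ with respect to $v$ and $\cU$ are $B$ and $B_1$. Hence $\cH'=-(\Delta v+B,\partial_tv)-(B_1,\partial_t\cU)$. Since $\mathfrak n$ is invariant under a simultaneous phase rotation of $v$ and $\cU$,
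\[
(B,\mathcal Dv)+(B_1,\mathcal D\cU)=2\int\nabla\phi\cdot\nabla\mathfrak n=-2\int\Delta\phi\;\mathfrak n .
\]
Integrating by parts in $(\Delta v,(\mathcal D+\Delta\phi)v)$, we obtain
\begin{equation}\label{Hid}
\begin{aligned}
-\cH'={}&2\int\nabla^2\phi(\nabla v,\nabla\bar v)-\frac12\int\Delta^2\phi\,|v|^2+\int\nabla\mu\cdot\im(\bar v\nabla v)\\
&+\int\Delta\phi\,\big(2\mathfrak n-\re(B\bar v)\big)+\big(B_1,(\partial_t+\mathcal D)\cU\big)+(\Delta v+B,\Sigma).
\end{aligned}
\end{equation}

\emph{Step 2: the first four terms.} Let $\Omega=\{\min_j|X_j|\ge t^{1/3}\}$. On $\Omega$ we have $\chi_0=1$. By \eqref{phi}, $\nabla^2\phi$ vanishes outside $\Omega$, $|\nabla^2\phi|\lesssim t^{-1}$, and $\nabla^2\phi\le\frac{1+o(1)}{2t}\mathrm{Id}$. The functions $\Delta^2\phi$ and $\nabla\mu$ are supported in the shells $t^{1/3}\le|X_j|\le t^{2/5}$. There
\[
|\Delta^2\phi|\lesssim(t\log t)^{-1}|X_j|^{-2},\qquad|\nabla\mu|\lesssim t^{-2}|X_j| .
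\]
On $\Omega$ we also have $|\cW|\lesssim t^{-2/3}\sum|X_j|^{-2}$, and $|\mathfrak n|+|B||v|\lesssim|\cW||v|^2+|v|^3$ everywhere. By Hardy's inequality, the first four terms of \eqref{Hid} add up to at most
\begin{equation}\label{four}
\frac{1+o(1)}t\|\nabla(\chi_0v)\|_2^2+Ct^{-6/5}\|\nabla v\|_2^2 .
\end{equation}

\emph{Step 3: the last two terms.} Let $\psi_j=\Theta_j-\phi$. Then $\nabla\psi_j=0$ where $|X_j|\le t^{1/3}$, and $|\nabla\psi_j|\lesssim|X_j|/t$ everywhere. Write $e^{-i\phi}\cW^b_j=e^{i\psi_j}V_j$, where $V_j$ is a rescaled translate of $W$. A direct computation gives
\[
(\partial_t+\mathcal D)(e^{i\psi_j}V_j)=-e^{i\psi_j}\big((2\nabla\psi_j+b_j')\cdot\nabla V_j+i|\nabla\psi_j|^2V_j\big).
\]
This is $O(t^{-5/3}\langle X_j\rangle^{-2})$. So the fifth term of \eqref{Hid} is $O(t^{-5/3}\|\nabla v\|_2^2)$.

By \eqref{S}, $\|\nabla(e^{-i\phi}S)\|_2\lesssim t^{-4}$. Since $\|B\|_{3/2}\lesssim\|v\|_3$, the contribution of $S$ to the last term is $O(t^{-4}\|\nabla v\|_2)$.

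Finally, $e^{-i\phi}\Xi_j=e^{i\psi_j}h_j$ with $h_j=b_j'\cdot\nabla V_j$, and $\Delta h_j+2V_jh_j=0$. Using this cancellation and \eqref{F},
\begin{align*}
(\Delta v+B,e^{i\psi_j}h_j)={}&(v,ie^{i\psi_j}\nabla\psi_j\cdot\nabla h_j)-(\nabla v,ie^{i\psi_j}h_j\nabla\psi_j)\\
&+O\Big(\int\Big(|v|^2+\sum_{k\ne j}w_k|v|\Big)|h_j|\Big).
\end{align*}
We have $\|\nabla\psi_j\cdot\nabla h_j\|_{3/2}+\|h_j\nabla\psi_j\|_2\lesssim t^{-4/3}|b'|$. So the whole expression is $O(t^{-4/3}|b'|\,\|\nabla v\|_2)$.

By \eqref{boot} and Lemma \ref{modul}, all these errors are $o(t^{-13/2})$, as is the second term in \eqref{four}. The first term in \eqref{four} is at most $(1+o(1))t^{-13/2}$. This proves (a). \qed\vspace{2mm}

\emph{Proof of Lemma \ref{energy}(b):} We start from
\begin{equation}\label{ims}
\|\nabla v\|_2^2=\sum_{j=0}^N\|\nabla(\chi_jv)\|_2^2-\sum_{j=0}^N\int|\nabla\chi_j|^2|v|^2 .
\end{equation}
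By Hardy's inequality, the last sum is $O((\log t)^{-2}\|\nabla v\|_2^2)$. By \eqref{F},
\[
2\int\mathfrak n=(F'(\cU)v,v)+O(\|v\|_3^3).
\]
On the support of $\chi_0$ we have $|\cU|\lesssim t^{-1/3}\sum|X_j|^{-2}$. On the support of $\chi_j$, $j\ge1$, we have $\phi=\Theta_j-\theta_j$, and the other solitons are $O(t^{-4})$. Put $v_j=\cT_j^{-1}(\chi_j\eps)$. Then, by \eqref{boot},
\[
2\cH=\|\nabla(\chi_0v)\|_2^2+\sum_{j=1}^N\cQ(v_j)+o(t^{-11/2}).
\]
Since $\cY_2$ is a Schwartz function, $(v_j,\cY_2)=\frac12(\alpha_j^++\alpha_j^-)+O(t^{-3})=O(t^{-3})$. Lemma \ref{coer} gives the first inequality of (b), with
\[
\cK^2=\|\nabla(\chi_0v)\|_2^2+c_0\sum_{j=1}^N\|\nabla v_j^\perp\|_2^2 .
\]

It remains to bound $z_j=v_j-v_j^\perp\in\mathcal Z$. Let $h$ be one of $W$, $i\Lambda W$, $\partial_aZ$. By hypothesis and \eqref{orth}, $[h]_j=O(t^{-3})$. The region $|x|\ge t^3$ contributes $O(t^{-3}\|\eps\|_2)$ to the integral defining $[h]_j$. In the ball $|x|\le t^3$, write
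\[
\cT_j^{-1}\eps=z_j+v_j^\perp+\cT_j^{-1}((1-\chi_j)\eps),\qquad 0\le1-\chi_j\le\chi_0+\sum_{k\ne0,j}\chi_k .
\]
We have $\||x|h\|_{L^2(|x|\le t^3)}\lesssim(\log t)^{1/2}$. By Hardy's inequality, $v_j^\perp$ and the term with $\chi_0$ contribute $O((\log t)^{1/2}\cK)$. The terms with $\chi_k$ contribute $O(t^{-8/3}\|\eps\|_3)$. Hence
\[
\Big|\re\int_{|x|\le t^3}z_j\bar h\,dx\Big|\lesssim(\log t)^{1/2}\cK+t^{-3}.
\]
The $L^2$ pairing between $\{\Lambda W,iW,\partial_aW\}$ and $\{W,i\Lambda W,\partial_aZ\}$ is diagonal. It is invertible, since $(\Lambda W,W)=-\|W\|_2^2$ and $(\nabla W,\nabla Z)\ne0$. So $\|\nabla z_j\|_2\lesssim(\log t)^{1/2}\cK+t^{-3}$ for large $t$. The second inequality of (b) now follows from \eqref{ims}. \qed

\begin{thebibliography}{99}

\bibitem{Au} T. Aubin, \emph{\'Equations diff\'erentielles non lin\'eaires et probl\`eme de Yamabe concernant la courbure scalaire}, J. Math. Pures Appl. 55 (1976).

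\bibitem{Caz} T. Cazenave, \emph{Semilinear Schr\"odinger equations}, Courant Lecture Notes 10, AMS, 2003.

\bibitem{CW} T. Cazenave and F. Weissler, \emph{The Cauchy problem for the critical nonlinear Schr\"odinger equation in $H^s$}, Nonlinear Anal. 14 (1990).

\bibitem{ChW} M. Chen and H. Wang, \emph{Dynamics of subcritical threshold solutions for the three-dimensional energy-critical NLS}, arXiv:2611.09185.

\bibitem{CH} P.-H. Chung and D. Han, \emph{Threshold scattering for the three-dimensional focusing energy-critical nonlinear Schr\"odinger equation}, arXiv:2610.10658.

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, \emph{Global well-posedness and scattering for the energy-critical nonlinear Schr\"odinger equation in $\R^3$}, Ann. of Math. 167 (2008).

\bibitem{CMM} R. C\^ote, Y. Martel and F. Merle, \emph{Construction of multi-soliton solutions for the $L^2$-supercritical gKdV and NLS equations}, Rev. Mat. Iberoam. 27 (2011).

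\bibitem{Do} B. Dodson, \emph{Global well-posedness and scattering for the focusing, cubic Schr\"odinger equation in dimension $d=4$}, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019).

\bibitem{DKM} T. Duyckaerts, C. Kenig and F. Merle, \emph{Soliton resolution for the radial critical wave equation in all odd space dimensions}, Acta Math. 230 (2023).

\bibitem{DM} T. Duyckaerts and F. Merle, \emph{Dynamic of threshold solutions for energy-critical NLS}, Geom. Funct. Anal. 18 (2009).

\bibitem{Je} J. Jendrej, \emph{Construction of two-bubble solutions for the energy-critical NLS}, Anal. PDE 10 (2017).

\bibitem{JL} J. Jendrej and A. Lawrie, \emph{Two-bubble dynamics for threshold solutions to the wave maps equation}, Invent. Math. 213 (2018).

\bibitem{JLX} J. Jendrej, X. Li and G. Xu, \emph{Construction of two-bubble solutions for the energy-critical NLS in dimension 6}, arXiv:2608.16186.

\bibitem{Ka} T. Kato, \emph{Wave operators and similarity for some non-selfadjoint operators}, Math. Ann. 162 (1966).

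\bibitem{KT} M. Keel and T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. 120 (1998).

\bibitem{KM} C. Kenig and F. Merle, \emph{Global well-posedness, scattering and blow-up for the energy-critical, focusing, non-linear Schr\"odinger equation in the radial case}, Invent. Math. 166 (2006).

\bibitem{KV} R. Killip and M. Visan, \emph{The focusing energy-critical nonlinear Schr\"odinger equation in dimensions five and higher}, Amer. J. Math. 132 (2010).

\bibitem{KVn} R. Killip and M. Visan, \emph{Nonlinear Schr\"odinger equations at critical regularity}, in Evolution Equations, Clay Math. Proc. 17, 2013.

\bibitem{LZ} D. Li and X. Zhang, \emph{Dynamics for the energy critical nonlinear Schr\"odinger equation in high dimensions}, J. Funct. Anal. 256 (2009).

\bibitem{MMMZ} Z. Ma, C. Miao, J. Murphy and J. Zheng, \emph{Dynamics of subcritical threshold solutions for the 4d energy-critical NLS}, preprint (2025).

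\bibitem{MMYZZ} Z. Ma, C. Miao, K. Yang, X. Zhang and J. Zheng, \emph{Threshold and below-threshold dynamics for the energy-critical NLS: the higher-kinetic-energy regime}, arXiv:2610.22447.

\bibitem{MM06} Y. Martel and F. Merle, \emph{Multi solitary waves for nonlinear Schr\"odinger equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 23 (2006).

\bibitem{MM11} Y. Martel and F. Merle, \emph{Inelastic interaction of nearly equal solitons for the quartic gKdV equation}, Invent. Math. 183 (2011).

\bibitem{MM16} Y. Martel and F. Merle, \emph{Construction of multi-solitons for the energy-critical wave equation in dimension 5}, Arch. Ration. Mech. Anal. 222 (2016).

\bibitem{MM18} Y. Martel and F. Merle, \emph{Inelasticity of soliton collisions for the 5D energy critical wave equation}, Invent. Math. 214 (2018).

\bibitem{Me} F. Merle, \emph{Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity}, Comm. Math. Phys. 129 (1990).

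\bibitem{NR} K. Nakanishi and T. Roy, \emph{Global dynamics above the ground state for the energy-critical Schr\"odinger equation with radial data}, arXiv:1510.04479.

\bibitem{Pe} G. Perelman, \emph{Two soliton collision for nonlinear Schr\"odinger equations in dimension 1}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 28 (2011).

\bibitem{RS} P. Rapha\"el and J. Szeftel, \emph{Existence and uniqueness of minimal blow-up solutions to an inhomogeneous mass critical NLS}, J. Amer. Math. Soc. 24 (2011).

\bibitem{Rey} O. Rey, \emph{The role of the Green's function in a nonlinear elliptic equation involving the critical Sobolev exponent}, J. Funct. Anal. 89 (1990).

\bibitem{SW} E. M. Stein and G. Weiss, \emph{Introduction to Fourier analysis on Euclidean spaces}, Princeton University Press, 1971.

\bibitem{SZ} Q. Su and Z. Zhao, \emph{Dynamics of subcritical threshold solutions for energy-critical NLS}, arXiv preprint (2018).

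\bibitem{SZ2} Q. Su and Z. Zhao, \emph{Scattering below the ground state for the three-dimensional focusing energy-critical NLS}, arXiv:2609.30228.

\bibitem{Ta} G. Talenti, \emph{Best constant in Sobolev inequality}, Ann. Mat. Pura Appl. 110 (1976).

\bibitem{Tao} T. Tao, \emph{A (concentration-)compact attractor for high-dimensional non-linear Schr\"odinger equations}, Dyn. Partial Differ. Equ. 4 (2007).

\bibitem{Wa} G. N. Watson, \emph{A treatise on the theory of Bessel functions}, 2nd ed., Cambridge University Press, 1944.

\end{thebibliography}

\end{document}
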